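\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Xin}{X_{\mathrm{in}}}
\newcommand{\Xout}{X_{\mathrm{out}}}
\newcommand{\mout}{m_{\mathrm{out}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Perfect screening for $2$D Coulomb systems with short-range forces}
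\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Classical Coulomb fluids are expected to screen external charges perfectly, whatever the short-range forces between their particles. We prove this for planar systems in a non-zero uniform background, at every temperature and with no hypothesis on the decay of correlations. The particles may have hard cores, belong to several species and carry charges of both signs. Charged hard discs are covered at all densities below close packing. In every infinite-volume limit of the periodic Gibbs measures, the electric potential converges at large scales to a Gaussian free field whose variance depends only on the temperature. We deduce the Stillinger--Lovett sum rule, a perimeter law for charge fluctuations and the rigidity of the charge.
\end{abstract}

\section{Introduction}
\subsection{General setting}
We study charged particles on the torus $\T_L:=(\R/L\mathbb Z)^2$, in a uniform background of charge density $-\rho$, where $\rho>0$ and $\rho L^2$ is an integer. A configuration $X$ is a finite family of particles with positions $x_i\in\T_L$ and species $a_i\in A$. A particle of species $a$ carries a charge cloud $m_a$ of total charge $e_a\in\mathbb Z$ (point charges are included, see Section \ref{sec:assumptions}). The charge density is
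\[
q:=\sum_i m_i-\rho,\qquad m_i:=m_{a_i}(\cdot-x_i).
\]
We call $X$ \emph{neutral} if $\int q=0$. Its electric field is then $E:=-\nabla\varphi$, where $-\Delta\varphi=q$.

The short-range forces are given by Boltzmann factors $w_{ab}\ge0$, which may vanish and may jump. At inverse temperature $\beta>0$ the Gibbs measure is
\begin{equation}\label{gibbs}
d\PP_L(X):=\frac1{Z_L}\1_{\{X\text{ neutral}\}}\,e^{-\frac\beta2\int_{\T_L}|E|^2}\prod_{i<j}w_{a_ia_j}(x_i-x_j)\,dX .
\end{equation}
Here $dX:=\sum_{N\geq 0}\frac1{N!}\prod_{i\le N}dx_i\,\lambda(da_i)$, and the finite measure $\lambda$ on $A$ encodes the activities. With a single species, neutrality fixes the number of particles and \eqref{gibbs} is a canonical ensemble.

\paragraph{Motivations.}
The basic example is the \emph{primitive model} of an electrolyte, made of charged hard discs. In the plane it also describes vortices with a finite core in a superconducting film, where $\rho$ is the applied magnetic field \cite{Minnhagen}.

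Stillinger and Lovett \cite{SL} predicted that in a conducting Coulomb system the structure factor of the charge has a universal form at small wave vectors $p$. In our units it reads
\begin{equation}\label{SLformal}
\sS(p)\sim|p|^2/\beta .
\end{equation}
The densities, charges and short-range forces do not appear. The relation says that a slowly varying external charge is completely screened. It can fail: neutral planar lattice gases have an insulating Kosterlitz--Thouless phase, as proved by Fr\"ohlich and Spencer \cite{FS}. The problem is to decide when \eqref{SLformal} holds, starting from the Gibbs measure alone.

\paragraph{Results that rely on decay of correlations.}
For general short-range forces, \eqref{SLformal} has been derived under clustering assumptions \cite{MG,Martin}. The same is true of the perimeter law for the charge \cite{MY} and of its rigidity \cite{GL}. Clustering is known in weakly coupled regimes, see \cite{BF,Yang} and the reviews \cite{BM,Lewin}. It is not expected at critical points or in solid phases.

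\paragraph{Results for the one-component plasma.}
Much more is known for identical point charges with no other interaction. Convergence to the Gaussian free field was proved in the determinantal case in \cite{RV,AHM}, and at all temperatures by Lebl\'e and Serfaty \cite{LS} and by Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY2}, see also \cite{Serfaty}. Local laws were obtained in \cite{Leble,BBNY1,AS}. For hyperuniformity and rigidity we refer to \cite{LebleHU,LebleDLR,LR}. Very recently, Boursier and Lebl\'e \cite{BL} proved exponential decay of correlations at and above the determinantal temperature.

The proofs in \cite{LS,BBNY2} combine a smooth displacement of the particles with precise expansions of the free energy, which use the scale invariance of the logarithm. A short-range force destroys this invariance, and a hard core makes the energy singular under displacements.

\paragraph{General short-range forces.}
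In this paper we prove \eqref{SLformal}, and the central limit theorem behind it, for all superstable finite-range interactions whose Boltzmann factors have bounded variation. There is no restriction on the temperature, and we assume nothing about clustering, ergodicity or phase transitions. To our knowledge this was open at low temperature even for one species of charged hard discs.

\subsection{Preliminary notation and definitions}
We write $D(x,r)$ for the closed disc of center $x$ and radius $r$, and $K_R$ for the square $(-R,R)^2$. When $R>L/2$, the symbol $K_R$ stands for the whole torus. We let $n(x)$ be the number of particles in $D(x,2)$ and define the \emph{local energy}
\[
\cH(\Omega):=\int_\Omega\big(|E|^2+n^2\big).
\]
For a test function $\xi$ and a scale $\ell\geq 1$ we set
\[
Q(\xi):=\int\xi\,q,\qquad \xi_\ell:=\xi(\cdot/\ell),\qquad v(\xi):=\frac1\beta\int_{\R^2}|\nabla\xi|^2 .
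\]
Note that $v(\xi_\ell)=v(\xi)$. By neutrality and translation invariance, $Q(\xi)$ is centered.

Extending configurations periodically, we view $\PP_L$ as a stationary marked point process on $\R^2$. A \emph{limit state} is a weak limit of $\PP_L$, for the vague topology on configurations, along a sequence $L\to\infty$. Its \emph{structure factor} is the measure $\sS$ such that
\[
\Var Q(\xi)=(2\pi)^{-2}\int|\hat\xi|^2\,d\sS,\qquad \hat\xi(p):=\int\xi(x)e^{-ip\cdot x}dx .
\]
The letters $c,C$ denote positive constants that depend on the model and on $\beta$, but never on $L$ or $\ell$. When a test function is present they may also depend on it. We always take $L$ larger than such a constant.

\subsection{Statement of the results}
Throughout, $\beta>0$ is arbitrary and Assumptions \ref{ass:charges}--\ref{ass:carrier} of Section \ref{sec:assumptions} are in force.

\begin{theo}\label{th:clt}
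Limit states exist. In every limit state, and for every non-zero $\xi\in C^3_c(\R^2)$, the law of $Q(\xi_\ell)$ converges in total variation to the Gaussian law $\mathcal N(0,v(\xi))$ as $\ell\to\infty$. Moreover $\EE\, e^{sQ(\xi_\ell)}\to e^{s^2v(\xi)/2}$ for all $s\in\R$.
\end{theo}

Since $Q(\xi)=\int\varphi\,(-\Delta\xi)$, this says that $\sqrt\beta\,\varphi(\ell\,\cdot)$ converges to the Gaussian free field. It also expresses perfect screening. Inserting the external charge $-\Delta\xi_\ell$ multiplies the partition function by $e^{-\beta^2v(\xi)/2}\,\EE\, e^{-\beta Q(\xi_\ell)}$, which tends to $1$. Thus the free energy cost of this charge vanishes, although its bare energy does not depend on $\ell$.

\begin{coro}[Stillinger--Lovett sum rule]\label{co:SL}
In every limit state, the measures $\sS_\ell(B):=\ell^4\,\sS(\ell^{-1}B)$ converge vaguely to $\beta^{-1}|p|^2dp$ as $\ell\to\infty$.
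\end{coro}

\begin{coro}[Perimeter law and rigidity]\label{co:rigid}
In every limit state, $\Var Q(\1_{D(0,R)})\le CR$ for all $R\ge1$. For every bounded Borel set $\Omega$, the charge $\sum_{x_i\in\Omega}e_{a_i}$ is almost surely a function of the configuration outside $\Omega$.
\end{coro}

Theorem \ref{th:clt} follows from an estimate in finite volume.

\begin{theo}\label{th:finite}
For each $L$ there is a function $\eps_L:[1,\infty)\to(0,\infty)$ satisfying
\begin{equation}\label{eps}
\eps_L\le C,\qquad\int_1^\infty\eps_L(\ell)^2\,\frac{d\ell}\ell\le C,\qquad\eps_L(\ell')\le\max\Big(\frac\ell{\ell'},\frac{\ell'}\ell\Big)\eps_L(\ell),
\end{equation}
with the following property. For every non-zero $\xi\in C^3(\R^2)$ supported in $D(0,1)$ and every $1\le\ell\le L/4$, under $\PP_L$,
\begin{gather}
d_{\mathrm{TV}}\big(Q(\xi_\ell),\mathcal N(0,v(\xi))\big)+\big|\Var Q(\xi_\ell)-v(\xi)\big|\le C\eps_L(\ell),\label{rate}\\
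\EE\, e^{Q(\xi_\ell)}\le C.\label{expmom}
\end{gather}
\end{theo}

In particular the fluctuations are of order one at all scales. They are Gaussian up to an error $\delta$ at all dyadic scales except at most $C\delta^{-2}$ of them, uniformly in $L$. The proof rests on a local law valid down to the microscopic scale.

\begin{theo}\label{th:local}
For all $R\ge1$ we have $\EE\, e^{c\cH(K_R)}\le e^{CR^2}$ under $\PP_L$.
\end{theo}

\paragraph{Comments and open questions.}
The hypothesis $\rho>0$ is used in an essential way, and in view of \cite{FS} we do not expect Theorem \ref{th:clt} to hold at $\rho=0$ and low temperature. Our result shows that, for the continuum models considered here, an arbitrarily weak background excludes an insulating phase.

For the one-component plasma, the results of \cite{LS,BBNY2} hold in finite volume at every mesoscopic and macroscopic scale. We do not prove this for general forces: Theorem \ref{th:finite} allows a few exceptional scales, which may move with $L$. In the proof, an exceptional scale is one at which the mechanical stress varies in space, as might happen at a coexistence of phases. It would be interesting to know whether such scales can occur. We also treat only periodic boundary conditions.

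The argument is specific to the plane. In dimension $d\geq 3$, a law of large numbers for the stress is too weak to make its contribution negligible.

\subsection{Plan of the paper and sketch of the proof}
Section \ref{sec:def} states the assumptions. Section \ref{sec:energy} contains the deterministic estimates, including a screening lemma, and Section \ref{sec:local} proves the local law. In Section \ref{sec:ward} we derive an approximate Gaussian integration by parts, from which Section \ref{sec:conclusion} deduces the remaining results. Some auxiliary proofs are gathered in Section \ref{sec:additional}. The main steps are as follows.

\begin{enumerate}
\item If the energy near the boundary of a square is moderate, we can replace the particles inside by an ordered configuration that absorbs the incoming electric flux. This bounds the conditional density of the inside given the outside.
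\item We apply this bound at the largest scale where the energy is too high, and obtain the local law.
\item Displacing all particles along $\nabla\xi_\ell$ gives, for $Q=Q(\xi_\ell)$,
\[
\beta\rho\,\Big(\EE[Qf(Q)]-v(\xi)\,\EE[f'(Q)]\Big)\approx\EE\Big[f(Q)\int\nabla^2\xi_\ell:\Theta\Big],
\]
where $\Theta$ is the stress tensor. With hard cores, $\Theta$ has a singular part carried by contacts. The conditional bounds of the first two steps let us replace this part by a bounded field.
\item The stress is now a stationary field in $L^2$, and $\nabla^2\xi_\ell$ has integral zero. Hence the right-hand side is square-summable over dyadic scales. We never need to compute the stress or the free energy.
\end{enumerate}

Screening constructions of this type go back to \cite{SS}. Their use in a bootstrap on scales is due to Rota Nodari and Serfaty \cite{RNS} for minimizers and to Lebl\'e \cite{Leble} for Gibbs measures. We take from \cite{Leble} the separation of interior and exterior along a well-chosen boundary, and from \cite{AS} the control of exponential moments down to scale one. Ward identities are the basis of \cite{Johansson,AHM,LS,BBNY2}, and they were combined with Stein's method for one-dimensional log-gases in \cite{LLW}. The new points are the treatment of hard cores and contacts in the first three steps, and the last step.

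\section{Assumptions and main definitions}\label{sec:def}
\subsection{Assumptions on the interaction}\label{sec:assumptions}
We choose the unit of length so that the short-range forces have range at most $1/2$. Below, $M\ge2$ is a fixed constant.

\begin{assumption}\label{ass:charges}
The space $A$ is compact and metric. Each $m_a$ is supported in $D(0,1)$ and satisfies $\|m_a\|_{C^1}\le M$ and $e_a=\int m_a\in\mathbb Z$. The map $a\mapsto m_a$ is continuous for the uniform norm.
\end{assumption}

\begin{assumption}\label{ass:forces}
The functions $w_{ab}:\R^2\to[0,M]$ are measurable in $(a,b,x)$ and satisfy $w_{ab}(x)=w_{ba}(-x)$. They equal $1$ for $|x|\ge1/2$ and have total variation at most $M$. There is $\eta_0>0$ such that, for every configuration of $N$ particles in $\T_L$ and all shifts $|y_{ij}|\le\eta_0$,
\begin{equation}\label{superstable}
\prod_{i<j}w_{a_ia_j}(x_i-x_j+y_{ij})\le\exp\Big(MN-\frac1M\int_{\T_L}n^2\Big).
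\end{equation}
\end{assumption}

\begin{assumption}\label{ass:carrier}
There is a species $*$, called the \emph{carrier}, with $e_*=1$ and $\lambda(\{*\})>0$. For some $\sigma>0$ we have $w_{**}(x)\ge1/M$ when $|x|\ge\sigma$, and
\[
0<\rho<\frac2{\sqrt3\,\sigma^2}.
\]
\end{assumption}

Condition \eqref{superstable} is Ruelle's superstability \cite{Ruelle}, in a form that tolerates small shifts. It holds, for $M$ large, if all $w_{ab}$ vanish on a common neighborhood of $0$, since a non-zero product then forces $n\le C$. It also holds if $w_{ab}\le1$ everywhere and $w_{ab}\le1/2$ on a common neighborhood of $0$. Indeed, for fixed $r>0$, the integral $\int n^2$ is at most a constant times the sum of $N$ and the number of pairs at distance less than $r$. Assumption \ref{ass:carrier} says that the carriers alone can neutralize the background without reaching close packing.

By Newton's theorem, point charges can be replaced by radial clouds, the difference being absorbed in $w_{ab}$ and $\lambda$ (see Section \ref{sec:point}). The assumptions therefore cover:
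\begin{itemize}
\item one species of charged hard discs, at any density below close packing;
\item mixtures of hard discs with charges of both signs, possibly with square-well attractions or with polar molecules, whose orientation is part of the species;
\item the one-component plasma, with any additional finite-range repulsion whose Boltzmann factor has bounded variation.
\end{itemize}

\subsection{Reduction to smooth Boltzmann factors}
We say that the model is \emph{smooth} if the $w_{ab}$ are $C^1$ with uniformly bounded gradients and satisfy the assumptions above, with two relaxations: $w_{ab}=1$ is only required for $|x|\ge1$, and \eqref{superstable} only for $y_{ij}=0$.

\begin{lem}\label{lem:smooth}
It suffices to prove Theorems \ref{th:finite} and \ref{th:local} for smooth models, with constants that depend on the model only through $\beta,\rho,M,\sigma,\lambda(A)$ and $\lambda(\{*\})$.
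\end{lem}

The proof is in Section \ref{sec:additional}. Until the end of Section \ref{sec:prooffinite}, the model is smooth and the constants are of this kind. In particular they do not involve $\|\nabla w_{ab}\|_\infty$.

\subsection{Weights and the virial}
We abbreviate $w_{ij}:=w_{a_ia_j}(x_i-x_j)$ and $\nabla w_{ij}:=(\nabla w_{a_ia_j})(x_i-x_j)$. In Sections \ref{sec:energy} and \ref{sec:local} we allow a bounded one-body term $U$ in the Gibbs measure, and the constants may depend on $\sup|U|$. We write
\[
w(X):=\prod_{i<j}w_{ij}\prod_ie^{U(x_i,a_i)},\qquad W(X):=\1_{\{X\text{ neutral}\}}\,e^{-\frac\beta2\int|E|^2}\,w(X).
\]
When $w(X)>0$ we define
\[
\cU(x):=1+\cH(D(x,3)),\qquad\cV(x):=\sum_{i:\,|x_i-x|\le1}\ \sum_{j\ne i}\frac{|\nabla w_{ij}|}{w_{ij}} .
\]
The quantity $\cV$ measures the short-range forces near $x$. As the smoothing of a hard core is removed, it concentrates on rare near-contacts, so we can only hope to bound its first moment.

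We will use the following consequence of the orthogonality of gradients and divergence-free fields:
\begin{equation}\label{minimal}
\int_{\T_L}|E|^2\le\int_{\T_L}|E'|^2\quad\text{for every $E'\in L^2(\T_L,\R^2)$ with $\dv E'=q$.}
\end{equation}

\section{Preliminary estimates on the energy}\label{sec:energy}
\subsection{Pointwise bounds}
\begin{lem}\label{lem:pointwise}
For every neutral configuration and every $x$, we have $|E(x)|^2+n(x)^2\le C\,\cU(x)$.
\end{lem}
\begin{proof}
Cover $D(x,2)$ by a bounded number of unit discs centered in $D(x,2)$. One of them contains at least $n(x)/C$ particles. On that disc, which lies in $D(x,3)$, we have $n\ge n(x)/C$. This bounds $n(x)^2$.

By Newton's theorem, $E(x)$ minus the average of $E$ over $D(x,1)$ is the value at $x$ of the convolution of $q$ with the integrable kernel $y(1-|y|^2)_+/(2\pi|y|^2)$. Since $|q|\le\rho+Mn(x)$ on $D(x,1)$, the bound on $E(x)$ follows.
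\end{proof}

\begin{lem}\label{lem:stable}
Let $Y$ be a configuration of $N$ particles, not necessarily neutral, with $w(Y)>0$. With $n$ and $\cV$ computed from $Y$,
\[
(1+\cV(0))\,w(Y)\le F(Y)\,e^{-\frac1M\int n^2},\qquad F(Y):=e^{CN}\Big(1+\sum_{i\ne j}|\nabla w_{ij}|\Big).
\]
For every square $K$ with $|K|\ge1$, the integral of $F(Y)\,dY$ over configurations in $K$ is at most $e^{C|K|}$.
\end{lem}
\begin{proof}
The term $w(Y)$ is bounded by \eqref{superstable}. Next, $w(Y)/w_{ij}\le e^{CN}w(Y\setminus\{i\})$. We apply \eqref{superstable} to $Y\setminus\{i\}$, noting that the removal of one particle lowers $\int n^2$ by at most $8\pi N$. This gives the first claim. Since $\int|\nabla w_{ab}|\le M$, the integral of $F$ is at most
\[
\big(1+e^{2C}\lambda(A)^2M|K|\big)\exp\big(e^C\lambda(A)|K|\big).\qedhere
\]
\end{proof}

\subsection{Filling a square with carriers}
Fix $\sigma'>\sigma$ and $\delta_0\in(0,\rho)$ such that $\rho+\delta_0<2/(\sqrt3\,\sigma'^2)$.

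\begin{lem}\label{lem:filling}
There is a constant $b$ such that the following holds. Let $K$ be a square of side between $b$ and $L$, and let $\tau:K\to[-\delta_0,\delta_0]$ be such that $\int_K(\rho+\tau)$ is an integer. There is a set $\mathcal Y$ of configurations of carriers in $K$, of $dY$-measure at least $e^{-C|K|}$, such that for each $Y\in\mathcal Y$:
\begin{enumerate}
\item The particles are at distance at least $2$ from $\partial K$, and $w(Y)\ge e^{-C|K|}$.
\item With $m_Y$ the sum of the clouds of $Y$, there is a field $J_Y$ vanishing outside $K$ such that
\[
\dv J_Y=m_Y-(\rho+\tau)\1_K,\qquad\int|J_Y|^2\le C|K|.
\]
\end{enumerate}
\end{lem}
The proof is postponed to Section \ref{sec:additional}. Taking for $K$ a fundamental domain and $\tau=0$, and using \eqref{minimal}, we get
\begin{equation}\label{Zlower}
Z_L\ge e^{-CL^2}.
\end{equation}

\subsection{The screening lemma}
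Let $K=K_s$ with $s+10\le L/2$, and let $\Lambda_s:=K_{s+10}\setminus K_{s-10}$. We split a configuration as $X=\Xin\cup\Xout$, according to whether the particles lie in $K$ or not. The conditional partition function is
\[
Z(\Xout):=\int W(\Xout\cup Y)\,dY,
\]
where $Y$ ranges over the configurations in $K$.

\begin{lem}\label{lem:screening}
There is a constant $C_1$ such that the following holds. Let $s\le u\le s^2/C_1$, and let $X$ be a neutral configuration with field $E$ and with $\cH(\Lambda_s)\le u$. Then
\[
Z(\Xout)\ge w(\Xout)\exp\Big(-\frac\beta2\int_{K^c}|E|^2-C\big(s^2+u^{3/2}\big)\Big).
\]
\end{lem}
\begin{proof}
\textbf{Step 1.} \emph{Cutting off the field.}
Let $\chi$ be a $1$-Lipschitz function with values in $[0,1]$, equal to $0$ on $K_{s+1}$ and to $1$ outside $K_{s+2}$. It vanishes on the clouds of $\Xin$. If $\mout$ is the sum of the clouds of $\Xout$, then
\[
\dv(\chi E)=\mout-\rho\1_{K^c}+\gamma,\qquad\gamma:=\nabla\chi\cdot E-(1-\chi)\mout+\rho(\1_{K^c}-\chi).
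\]
The function $\gamma$ is supported in the frame $K_{s+2}\setminus K_{s-1}$, and $|\gamma|\le C(1+|E|+n)$. By Lemma \ref{lem:pointwise} and since $s\le u$,
\[
\|\gamma\|_\infty\le C\sqrt u,\qquad\int\gamma^2\le Cu .
\]

\textbf{Step 2.} \emph{Spreading the excess charge.}
For $\omega\in\{-1,1\}^2$, let $\gamma_\omega$ be the restriction of $\gamma$ to the quadrant that contains $\omega$. A line $r\mapsto y+r\omega$ meets the support of $\gamma_\omega$ for $r$ in an interval of length at most $3$.

Choose $d=C\sqrt u$, with $C\geq 1$ so large that $12\|\gamma\|_\infty\le\delta_0d$. If $C_1$ is large, then $d+2<s$ and $2s\ge b$. Let $\kappa$ equal $1$ on $[0,2]$ and decrease affinely to $0$ on $[2,d+2]$. In planar coordinates, set
\[
J(y):=\sum_\omega\omega\int_0^{d+2}\kappa(r)\gamma_\omega(y+r\omega)\,dr,\qquad\tau(y):=\frac1d\sum_\omega\int_2^{d+2}\gamma_\omega(y+r\omega)\,dr .
\]
An integration by parts in $r$ gives $\dv J=\tau-\gamma$ in the sense of distributions. The field $J$ is supported in $\overline K_{s+2}$, the function $\tau$ is supported in $\overline K$, and $|\tau|\le\delta_0$. The Cauchy--Schwarz inequality on intervals of length $3$ yields
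\[
\int|J|^2\le Cd\int\gamma^2\le Cu^{3/2}.
\]

\textbf{Step 3.} \emph{Inserting the carriers.}
We have $\dv(\chi E+J)=\mout-\rho\1_{K^c}+\tau$. Integrating over the torus shows that $\int_K(\rho+\tau)=\rho L^2-\int\mout$, which is an integer. We may thus apply Lemma \ref{lem:filling}. For $Y\in\mathcal Y$, the field $E':=\chi E+J+J_Y$ satisfies
\[
\dv E'=\mout+m_Y-\rho .
\]
In particular $\Xout\cup Y$ is neutral. Outside $K_{s+2}$ we have $E'=E$, while
\[
\int_{K_{s+2}}|E'|^2\le3\int_{\Lambda_s}|E|^2+3\int|J|^2+3\int|J_Y|^2\le C\big(s^2+u^{3/2}\big).
\]
By \eqref{minimal}, the field of $\Xout\cup Y$ has squared norm at most $\int_{K^c}|E|^2+C(s^2+u^{3/2})$. The particles of $Y$ are at distance at least $2$ from $\Xout$, so $w(\Xout\cup Y)=w(\Xout)w(Y)$. Integrating over $\mathcal Y$ concludes the proof.
\end{proof}

\section{Local laws}\label{sec:local}
Let $\cF_R$ be the $\sigma$-algebra generated by the particles outside $K_R$. It is trivial when $R>L/2$.

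\subsection{From one scale to the next}
\begin{prop}\label{prop:step}
There are constants $c,C,t_0$ such that, for all $t\ge t_0$ and $R\ge t^3$, almost surely
\begin{equation}\label{step}
\EE\Big[(1+\cV(0))\,e^{c\cH(K_R)}\,\1_{\{\cH(K_{2R})\le4tR^2\}}\,\Big|\,\cF_{2R}\Big]\le e^{CR^2}.
\end{equation}
\end{prop}
It is important that $c$ and $C$ do not depend on $t$.
\begin{proof}
Let $c:=\min(\beta/2,1/M)$. Lemma \ref{lem:stable} and \eqref{Zlower} give $\EE[(1+\cV(0))e^{c\cH(\T_L)}]\le e^{CL^2}$. This settles the case $R>L/4$, so we assume that $R\le L/4$.

\textbf{Step 1.} \emph{Choice of a boundary.}
For $s=R+10,R+30,\dots$ with $s\le2R-10$, the layers $\Lambda_s$ are disjoint subsets of $K_{2R}$. There are between $R/40$ and $R$ of them. If $\cH(K_{2R})\le4tR^2$, at least one of the events
\[
G_s:=\{\cH(\Lambda_s)\le u\},\qquad u:=160\,tR,
\]
must occur. Since $t\le R^{1/3}$, we have $u^{3/2}\le CR^2$, and $s\le u\le s^2/C_1$ if $t_0$ is large.

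\textbf{Step 2.} \emph{Bounding the conditional density.}
Fix $s$ and let $K=K_s$. Given $\Xout$, the configuration $\Xin$ has density $W(X)/Z(\Xout)$ with respect to $d\Xin$.

Consider a pair at distance less than $1$, with $x_i$ in $K$ and $x_j$ outside. Both particles are counted in $n(y)$ for all $y\in D(x_i,1)$, and this disc lies in $\Lambda_s$. On $G_s$ there are therefore at most $u$ such pairs, and $w(X)\le M^uw(\Xin)w(\Xout)$. Lemma \ref{lem:screening} now gives, on $G_s$,
\[
\frac{W(X)}{Z(\Xout)}\le w(\Xin)\exp\Big(-\frac\beta2\int_K|E|^2+CR^2\Big).
\]

\textbf{Step 3.} \emph{Integration.}
Both $\cV(0)$ and the restriction of $n$ to $K_R$ depend only on $\Xin$. By Lemma \ref{lem:stable},
\[
(1+\cV(0))\,e^{c\cH(K_R)}\,\1_{G_s}\,\frac{W(X)}{Z(\Xout)}\le e^{CR^2}F(\Xin).
\]
The integral of the right-hand side over $\Xin$ is at most $e^{CR^2}$. We take the conditional expectation given $\cF_{2R}\subset\cF_s$ and sum over $s$.
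\end{proof}

\subsection{The bootstrap on scales}
With $c,C$ as in \eqref{step}, we increase $t_0$ so that $ct_0\ge2C+2$. Fix $t\ge t_0$ and $R\ge t^3$, and let $R_k:=2^kR$ for $k\ge0$. Call an index $k$ \emph{bad} if $\cH(K_{R_k})>tR_k^2$. Since $\cH(\T_L)$ is finite, only finitely many indices are bad. Let $B_k$ be the event that $k$ is the largest one.

On $B_k$ we have $\cH(K_{R_k})>tR_k^2$ and $\cH(K_{2R_k})\le4tR_k^2$. Proposition \ref{prop:step} therefore gives
\begin{equation}\label{largestbad}
\EE\big[(1+\cV(0))\1_{B_k}\,\big|\,\cF_{2R_k}\big]\le e^{(C-ct)R_k^2}\le e^{-ctR_k^2/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:local} for smooth models]
Summing \eqref{largestbad} over $k$, we obtain
\begin{equation}\label{tail}
\PP_L\big(\cH(K_R)>tR^2\big)\le2e^{-ctR^2/2}\qquad\text{for }t\ge t_0,\ R\ge t^3.
\end{equation}
Now let $R\ge1$ be arbitrary and let $h\ge\max(t_0R^2,t_0^7)$. If $h\le R^{7/3}$, we apply \eqref{tail} with $t=h/R^2$. Otherwise we apply it with $t=h^{1/7}$ and with the larger radius $h^{3/7}$ in place of $R$. In both cases $\PP_L(\cH(K_R)>h)\le2e^{-ch/2}$. Integrating this tail gives $\EE\, e^{c\cH(K_R)/4}\le e^{CR^2}$.
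\end{proof}

\subsection{Conditional control of the virial}
From now on $R_k:=2^kt_0^3$.

\begin{lem}\label{lem:partition}
There is a partition $(A_k)_{k\ge0}$ of the configuration space such that $K_{2R_k}$ contains at most $CR_k^2$ particles on $A_k$, and
\begin{equation}\label{virialcond}
\EE\big[\cV(0)\1_{A_k}\,\big|\,\cF_{2R_k}\big]\le Ce^{-R_k^2}.
\end{equation}
Moreover, for every $x$,
\begin{equation}\label{moments}
\EE[\cU(x)^2]+\EE[\cV(x)]\le C .
\end{equation}
\end{lem}
\begin{proof}
Take $t=t_0$ and $R=t_0^3$ above. Let $A_k:=B_k$ for $k\ge1$, and let $A_0$ be the event that no $k\ge1$ is bad. On $A_k$ the index $k+1$ is not bad. The number of particles in $K_{2R_k}$ is then at most $C\int_{K_{2R_k}}n\le CR_k^2$.

For $k\ge1$, \eqref{virialcond} follows from \eqref{largestbad}. For $k=0$ it follows from \eqref{step}, because $R_0$ is a constant. Summing over $k$ and using Theorem \ref{th:local} gives \eqref{moments} at $x=0$. The other points follow by translation, which does not change $\sup|U|$.
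\end{proof}

\section{An approximate Gaussian integration by parts}\label{sec:ward}
In this section $U=0$, so that $\PP_L$ is translation invariant. We fix $\xi$ and $\ell$ as in Theorem \ref{th:finite}, and write
\[
Q:=Q(\xi_\ell),\qquad\psi:=\nabla\xi_\ell,\qquad D_\ell:=D(0,\ell+2).
\]
Thus $|\nabla^j\psi|\le C\ell^{-1-j}$ for $j=0,1,2$. Matrices carry the Frobenius product and norm.

\subsection{The Ward identity}
Let $\mathsf M:=E\otimes E-\frac12|E|^2I$ be the Maxwell tensor.

\begin{lem}\label{lem:ward}
If $f\in C^1(\R)$, and $f$ and $f'$ grow at most exponentially, then
\begin{equation}\label{ward}
\beta\rho\,\EE[Qf(Q)]=\EE[\Gamma f'(Q)]+\EE[\cR f(Q)],
\end{equation}
where $\Gamma:=\sum_i\psi(x_i)\cdot\int\psi\,m_i$ and
\begin{multline*}
\cR:=\sum_i\dv\psi(x_i)+\beta\sum_i\int(\psi(x_i)-\psi(y))\cdot E(y)\,m_i(y)\,dy\\
-\beta\int\nabla\psi:\mathsf M+\frac12\sum_{i\ne j}(\psi(x_i)-\psi(x_j))\cdot\frac{\nabla w_{ij}}{w_{ij}} .
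\end{multline*}
\end{lem}
\begin{proof}
Fix the number of particles and their species, subject to neutrality. Then $W$ is a $C^1$ function of the positions. It is non-negative, so its gradient vanishes wherever it does. Where $W>0$,
\[
\nabla_{x_i}\log W=\beta\int E\,m_i+\sum_{j\ne i}\frac{\nabla w_{ij}}{w_{ij}},\qquad\nabla_{x_i}Q=\int\psi\,m_i .
\]
The integral of $\sum_i\dv_{x_i}\big(\psi(x_i)f(Q)W\big)$ over the positions is zero. We integrate this identity over the species and sum it over $N$. This is legitimate by Lemma \ref{lem:stable}, because for fixed $L$ the other factors are bounded by $C_L^N$.

The pair term takes the stated form since $\nabla w_{ji}=-\nabla w_{ij}$. For the electric term we use $\sum_im_i=q+\rho$ and write
\[
\sum_i\psi(x_i)\cdot\int E\,m_i=\sum_i\int(\psi(x_i)-\psi)\cdot E\,m_i+\int\psi\cdot qE+\rho\int\psi\cdot E .
\]
As $E$ is a gradient, $qE=\dv\mathsf M$, so the second term equals $-\int\nabla\psi:\mathsf M$. The last term equals $-\rho\int\xi_\ell\dv E=-\rho Q$.
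\end{proof}

\subsection{The stress tensor}
We define two stationary matrix fields:
\begin{align*}
T(x)&:=\frac1\pi\sum_{|x_i-x|\le1}\Big(I+\beta\int(x_i-y)\otimes E(y)\,m_i(y)\,dy\Big)-\beta\,\mathsf M(x),\\
V(x)&:=\frac1{2\pi}\sum_{|x_i-x|\le1}\ \sum_{j\ne i}(x_i-x_j)\otimes\frac{\nabla w_{ij}}{w_{ij}} .
\end{align*}
We have $|V|\le\cV$, and $|T|\le C\cU$ by Lemma \ref{lem:pointwise}.

\begin{lem}\label{lem:taylor}
Almost surely,
\[
\big|\Gamma-\beta\rho\,v(\xi)\big|\le\frac C{\ell^3}\int_{D_\ell}\cU,\qquad\Big|\cR-\int\nabla^2\xi_\ell:(T+V)\Big|\le\frac C{\ell^3}\int_{D_\ell}(\cU+\cV).
\]
\end{lem}
\begin{proof}
Only particles with $|x_i|\le\ell+1$ contribute. Writing again $\sum_i m_i=q+\rho$ and $q=\dv E$, we find
\[
\Gamma=\rho\int|\psi|^2-\int\nabla|\psi|^2\cdot E+\sum_i\int(\psi(x_i)-\psi)\cdot\psi\,m_i .
\]
The first term is $\beta\rho\,v(\xi)$. The other two are at most $C\ell^{-3}\int_{D_\ell}(|E|+n)$ in absolute value.

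Let $H_i$ be the average of $\nabla^2\xi_\ell$ over $D(x_i,1)$. For $|y-x_i|\le1$,
\[
|\dv\psi(x_i)-H_i:I|\le C\ell^{-3},\qquad|\psi(x_i)-\psi(y)-H_i(x_i-y)|\le C\ell^{-3}.
\]
Making these substitutions in $\cR$ produces exactly $\int\nabla^2\xi_\ell:(T+V)$. The error due to particle $i$ is at most
\[
C\ell^{-3}\Big(1+\int_{D(x_i,1)}|E|+\sum_{j\ne i}\frac{|\nabla w_{ij}|}{w_{ij}}\Big).
\]
Averaging this bound over $x\in D(x_i,1)$ and summing over $i$ gives the claim.
\end{proof}

\subsection{Averaging out the contacts}
We have no uniform $L^2$ bound on $V$. We replace it by
\[
\overline V(0):=\sum_{k\ge0}\EE\big[V(0)\1_{A_k}\,\big|\,\cF_{2R_k}\big],
\]
and define $\overline V(x)$ by translating the configuration. By \eqref{virialcond}, $\overline V$ is a stationary field with $|\overline V|\le C$ almost surely.

\begin{lem}\label{lem:contact}
For every $1$-Lipschitz function $f$ and every $x$,
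\[
\big|\EE\big[f(Q)(V(x)-\overline V(x))\big]\big|\le\frac C\ell,\qquad\EE\big[|f(Q)|\,\cV(x)\big]\le C\,\EE|f(Q)|+\frac C\ell .
\]
\end{lem}
\begin{proof}
We will only use that $\xi_\ell$ is $C/\ell$-Lipschitz, so by translation we may take $x=0$. Let $N_k$ be the number of particles in $K_{2R_k}$. Define $Q_k$ from $Q$ by replacing $\int\xi_\ell\,m_i$ with $e_{a_i}\xi_\ell(0)$ for each of these particles. By neutrality, their total charge is determined by the other particles. Hence $Q_k$ is $\cF_{2R_k}$-measurable. Moreover $|Q-Q_k|\le CR_kN_k/\ell$.

Put $Y_k:=V(0)\1_{A_k}$ and $\overline Y_k:=\EE[Y_k\,|\,\cF_{2R_k}]$. Then $\EE[f(Q_k)(Y_k-\overline Y_k)]=0$, and so
\[
\big|\EE\big[f(Q)(Y_k-\overline Y_k)\big]\big|\le\frac{CR_k}\ell\,\EE\big[N_k(|Y_k|+|\overline Y_k|)\big]\le\frac C\ell R_k^3e^{-R_k^2}.
\]
For the term with $Y_k$ we used \eqref{virialcond} and the bound $N_k\le CR_k^2$ on $A_k$. For the term with $\overline Y_k$ we used the almost sure bound \eqref{virialcond} and $\EE N_k\le CR_k^2$, which follows from \eqref{moments}. Summing over $k$ proves the first claim.

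The same argument with $|f|$ and $\cV$ in place of $f$ and $V$ proves the second, since $\sum_k\EE[\cV(0)\1_{A_k}\,|\,\cF_{2R_k}]\le C$.
\end{proof}

\subsection{Summation over scales}
Let $\Theta:=T+\overline V$. This stationary field does not depend on $\xi$ or $\ell$, and $\EE|\Theta(0)|^2\le C$ by \eqref{moments}. We expand it as
\[
\Theta(x)=\sum_{p\in(2\pi/L)\mathbb Z^2}\Theta_p\,e^{ip\cdot x}.
\]
By stationarity, coefficients with distinct $p$ are orthogonal in $L^2(\PP_L)$, and $\sum_p\EE|\Theta_p|^2=\EE|\Theta(0)|^2$. We define
\begin{equation}\label{defeps}
\eps_L(\ell)^2:=\frac1{\ell^2}+\sum_{p\ne0}\min\Big(\ell|p|,\frac1{\ell|p|}\Big)^2\,\EE|\Theta_p|^2 .
\end{equation}
The first and third properties in \eqref{eps} hold by inspection. The second follows from $\int_0^\infty\min(r,1/r)^2\,dr/r=1$.

\begin{prop}\label{prop:stein}
For every $f\in C^1(\R)$ with bounded derivative,
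\[
\big|\EE[Qf(Q)]-v(\xi)\,\EE[f'(Q)]\big|\le C\big(\|f'\|_\infty+\|f(Q)\|_{L^2}\big)\,\eps_L(\ell).
\]
\end{prop}
\begin{proof}
We insert Lemma \ref{lem:taylor} in \eqref{ward}. The disc $D_\ell$ has area at most $C\ell^2$. By \eqref{moments} and the second claim of Lemma \ref{lem:contact}, the resulting errors are at most $C\ell^{-1}(\|f'\|_\infty+\|f(Q)\|_{L^2})$. Since $\int|\nabla^2\xi_\ell|\le C$, the first claim of Lemma \ref{lem:contact} lets us replace $V$ by $\overline V$ with an error of the same size. There remains the term $\EE[f(Q)\int\nabla^2\xi_\ell:\Theta]$.

As $\xi$ is $C^3$ with compact support, $|p|^2|\hat\xi(p)|\le C\min(|p|,1/|p|)$. Hence
\[
\EE\Big|\int\nabla^2\xi_\ell:\Theta\Big|^2\le\sum_p|\ell p|^4\,|\hat\xi(\ell p)|^2\,\EE|\Theta_p|^2\le C\eps_L(\ell)^2 .
\]
We conclude by the Cauchy--Schwarz inequality, after dividing by $\beta\rho>0$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}
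\subsection{Proof of Theorem \ref{th:finite}}\label{sec:prooffinite}
By Lemma \ref{lem:smooth} we may assume that the model is smooth. Write $v=v(\xi)$.

\textbf{Step 1.} \emph{The variance.}
Proposition \ref{prop:stein} with $f(y)=y$ gives $|\EE Q^2-v|\le C(1+\|Q\|_{L^2})\eps_L(\ell)$. Since $\eps_L\le C$, we first deduce that $\|Q\|_{L^2}\le C$, and then that $|\EE Q^2-v|\le C\eps_L(\ell)$.

\textbf{Step 2.} \emph{Normal approximation.}
Let $G$ have law $\mathcal N(0,v)$, and let $h$ be continuous with $|h|\le1$. Stein's equation
\[
vf'(y)-yf(y)=h(y)-\EE\, h(G)
\]
has a $C^1$ solution for which $\|f\|_\infty$ and $\|f'\|_\infty$ are bounded in terms of $v$ only \cite[Lemma 2.4]{CGS}. Proposition \ref{prop:stein} then gives $|\EE\, h(Q)-\EE\, h(G)|\le C\eps_L(\ell)$. Taking the supremum over $h$ completes the proof of \eqref{rate}.

\textbf{Step 3.} \emph{Exponential moments.}
For $s\in[0,1]$, let $\EE_s$ be the expectation under the probability measure proportional to $e^{sQ}d\PP_L$. This is a Gibbs measure with the one-body term $U(x,a)=s\int\xi_\ell\,m_a(\cdot-x)$, and $|U|\le\pi M\|\xi\|_\infty$. Thus \eqref{moments} holds for $\EE_s$, uniformly in $s$ and $\ell$.

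Lemma \ref{lem:taylor} implies $|\Gamma|+|\cR|\le C\ell^{-2}\int_{D_\ell}(\cU+\cV)$. Taking $f(y)=e^{sy}$ in \eqref{ward}, we get
\[
\beta\rho\,\EE_sQ=s\,\EE_s\Gamma+\EE_s\cR\le C .
\]
Hence $\log\EE\, e^Q=\int_0^1\EE_sQ\,ds\le C$, which is \eqref{expmom}. \qed

\subsection{Proof of Theorem \ref{th:clt}}
Theorem \ref{th:local} bounds the mean number of particles in each bounded set, and $A$ is compact. The family $(\PP_L)$ is therefore tight, and its limit points are stationary.

Fix a limit state. By \eqref{eps} and the Arzel\`a--Ascoli theorem, we may pass to a subsequence along which $\eps_L$ converges locally uniformly to a function $\eps$. This function also satisfies \eqref{eps}. Consequently
\[
\eps(\ell)^2\le C\int_\ell^{2\ell}\eps(r)^2\,\frac{dr}r\longrightarrow0\qquad\text{as }\ell\to\infty .
\]

After a dilation we may assume that $\xi$ is supported in $D(0,1)$. For fixed $\ell$, the map $X\mapsto Q(\xi_\ell)$ is continuous for the vague topology, and the total variation distance is lower semi-continuous under weak convergence. So in the limit state,
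\[
d_{\mathrm{TV}}\big(Q(\xi_\ell),\mathcal N(0,v(\xi))\big)\le C\eps(\ell)\longrightarrow0 .
\]
The bound \eqref{expmom} also passes to the limit, for every real multiple of $\xi$. This gives the uniform integrability needed for the convergence of the Laplace transforms, and of all moments. \qed

\subsection{Proof of Corollary \ref{co:SL}}
In a limit state, $q$ is a centered stationary field. It is continuous in mean square by Assumption \ref{ass:charges} and Theorem \ref{th:local}. By Bochner's theorem $\sS$ exists and is a finite measure.

Let $\xi\in C_c^\infty(\R^2)$ and $z\in\R^2$. By Theorem \ref{th:clt} and polarization, the covariance of $Q(\xi_\ell)$ and $Q((\xi(\cdot-z))_\ell)$ tends to $\beta^{-1}\int\nabla\xi\cdot\nabla\xi(\cdot-z)$. In Fourier variables,
\[
\int e^{ip\cdot z}|\hat\xi(p)|^2\,\sS_\ell(dp)\longrightarrow\frac1\beta\int e^{ip\cdot z}|\hat\xi(p)|^2|p|^2\,dp .
\]
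By L\'evy's continuity theorem, $|\hat\xi|^2\sS_\ell$ converges weakly to $\beta^{-1}|\hat\xi|^2|p|^2dp$. It remains to choose $\xi$ so that $\hat\xi$ does not vanish on a given compact set. \qed

\subsection{Proof of Corollary \ref{co:rigid}}
Since $\sS$ is finite, Corollary \ref{co:SL} implies
\begin{equation}\label{Sball}
\sS(D(0,r))\le Cr^4\qquad\text{for all }r>0 .
\end{equation}
In particular $\int|p|^{-3}d\sS<\infty$. The squared Fourier transform of $\1_{D(0,R)}$ is at most $CR|p|^{-3}$, and the perimeter law follows.

For rigidity we use the argument of Ghosh and Peres \cite{GP}. Let $\xi\in C_c^\infty(\R^2)$ equal $1$ on $D(0,1)$. The Fourier transform of $\xi_\ell$ is bounded by $C\ell^2\min(1,(\ell|p|)^{-3})$. With \eqref{Sball}, this gives
\[
\big|\EE\big[Q(\xi_{2^i})Q(\xi_{2^j})\big]\big|\le C4^{i+j}\int_0^\infty\min\big(1,(2^ir)^{-3}\big)\min\big(1,(2^jr)^{-3}\big)r^3dr\le C2^{-|i-j|}.
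\]
Therefore $\zeta_J:=J^{-1}\sum_{J<j\le2J}\xi_{2^j}$ satisfies $\EE\, Q(\zeta_J)^2\le C/J$. For large $J$, the function $\zeta_J$ equals $1$ on the cloud of every particle located in $\Omega$. The difference $\sum_{x_i\in\Omega}e_{a_i}-Q(\zeta_J)$ then depends only on the particles outside $\Omega$, and it converges in $L^2$ to $\sum_{x_i\in\Omega}e_{a_i}$. \qed

\section{Additional proofs}\label{sec:additional}
\subsection{Proof of Lemma \ref{lem:smooth}}
Let $w^\eta_{ab}$ be the convolution of $w_{ab}$ with a smooth radial probability density supported in $D(0,\eta)$, where $\eta\le\min(\eta_0,1/2)$. These functions take values in $[0,M]$, equal $1$ for $|x|\ge1$, and satisfy $\int|\nabla w^\eta_{ab}|\le M$. Averaging \eqref{superstable} over independent shifts $y_{ij}$ shows that they satisfy it without shifts. For small $\eta$, Assumption \ref{ass:carrier} holds with a fixed, slightly larger $\sigma$. We thus obtain smooth models with constants independent of $\eta$.

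Fix $L$ and let $\eta\to0$. The weights converge almost everywhere and are bounded by $e^{MN}$. By dominated convergence, the Gibbs measures converge in total variation, and so do the expectations of functions bounded by $C_L^N$. The functions $\eps_L^\eta$ satisfy \eqref{eps} uniformly in $\eta$. Along a subsequence they converge locally uniformly to a function $\eps_L$ that satisfies \eqref{eps}, and which is positive since $\eps^\eta_L(\ell)\ge1/\ell$. Theorem \ref{th:finite} passes to the limit, and so does Theorem \ref{th:local} by Fatou's lemma. \qed

\subsection{Proof of Lemma \ref{lem:filling}}
\textbf{Step 1.} \emph{Distributing the carriers.}
Cut $K$ into equal square cells $P_1,\dots,P_\nu$ of side between $b$ and $2b$, numbered so that consecutive cells share a side. Let
\[
I_j:=\int_{P_1\cup\dots\cup P_j}(\rho+\tau),\qquad N_j:=\lfloor I_j\rfloor-\lfloor I_{j-1}\rfloor,\qquad d_j:=\lfloor I_j\rfloor-I_j .
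\]
Then $0\le N_j\le(\rho+\delta_0)|P_j|+1$, $|d_j|\le1$ and $d_0=d_\nu=0$.

A triangular lattice of spacing $\sigma'$ has density $2/(\sqrt3\,\sigma'^2)>\rho+\delta_0$. If $b$ is large, $P_j$ therefore contains $N_j$ points of such a lattice at distance at least $3$ from $\partial P_j$. Let $\mathcal Y$ consist of the configurations with one carrier within distance $r:=\min(1,(\sigma'-\sigma)/2)$ of each chosen point.

The $dY$-measure of $\mathcal Y$ is $(\lambda(\{*\})\pi r^2)^{I_\nu}\ge e^{-C|K|}$. Carriers in different cells do not interact. Carriers in the same cell are at distance at least $\sigma$, so each interacts with a bounded number of others. It follows that $w(Y)\ge e^{-C|K|}$ and $|m_Y|\le C$.

\textbf{Step 2.} \emph{Constructing the field.}
Each cloud lies in its own cell, so $g_j:=(m_Y-\rho-\tau)\1_{P_j}$ has integral $d_j-d_{j-1}$. With $\pi_j:=\1_{P_j}/|P_j|$, we can write
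\[
m_Y-(\rho+\tau)\1_K=\sum_{j=1}^\nu\big(g_j-(d_j-d_{j-1})\pi_j\big)+\sum_{j=1}^{\nu-1}d_j(\pi_j-\pi_{j+1}).
\]
Each summand is bounded and has integral zero, and it is supported in a rectangle made of one or two cells. We solve the Neumann problem on this rectangle and extend the gradient by zero. The resulting field has the summand as its divergence, and its $L^2$ norm is bounded by Poincar\'e's inequality. Each cell belongs to at most three rectangles, so the sum $J_Y$ of these fields has the required properties. \qed

\subsection{Point charges}\label{sec:point}
Let $g:=-\frac1{2\pi}\log|\cdot|$, and let $G_L$ be the Green function of the torus with mean zero. The periodic energy of point charges $e_i=e_{a_i}$ in the background is
\[
\sum_{i<j}e_ie_j\,G_L(x_i-x_j)+\frac12\sum_ie_i^2\,\lim_{x\to0}(G_L-g)(x).
\]
Take a smooth radial probability density $m$ supported in $D(0,1/4)$, and put $m_a:=e_am$. By Newton's theorem, $\phi:=g-g*m*m$ is non-negative and vanishes for $|x|\ge1/2$. On the torus, $G_L=G_L*m*m+\phi-L^{-2}\int\phi$. The energy above is thus equal to
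\[
\frac12\int|E|^2+\sum_{i<j}e_ie_j\,\phi(x_i-x_j)-\frac12(g*m*m)(0)\sum_ie_i^2-\frac{\int\phi}{2L^2}\Big(\sum_ie_i\Big)^2 .
\]
The second term is absorbed in $w_{ab}$ and the third in $\lambda$. The last is constant by neutrality. The factor $e^{-\beta e_ae_b\phi}$ is radial and monotone. It is bounded outside a hard core, and it tends to $0$ at the origin when $e_ae_b>0$. This justifies the examples of Section \ref{sec:assumptions}.

Finally, let $Q^{\mathrm{pt}}(\xi):=\sum_ie_i\xi(x_i)-\rho\int\xi$, and let $\sS^{\mathrm{pt}}$ be its structure factor in a limit state. Then $\sS=|\hat m|^2\sS^{\mathrm{pt}}$ with $\hat m(0)=1$, so Corollary \ref{co:SL} also holds for $\sS^{\mathrm{pt}}$. For $r\ge1$ we have $\sS^{\mathrm{pt}}(D(0,r))\le Cr^2$, as for any stationary random measure with locally finite second moments. With \eqref{Sball}, this gives the perimeter law for $Q^{\mathrm{pt}}$. It also gives
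\[
\Var\big(Q^{\mathrm{pt}}(\xi_\ell)-Q(\xi_\ell)\big)=(2\pi)^{-2}\int|1-\hat m|^2\,\big|\widehat{\xi_\ell}\big|^2\,d\sS^{\mathrm{pt}}\le C\ell^{-2}\log(1+\ell).
\]
Hence $Q^{\mathrm{pt}}(\xi_\ell)$ converges in law to $\mathcal N(0,v(\xi))$ as well.

\end{document}
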